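\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{epigraph}
\usepackage{mathrsfs}
\usepackage{enumitem}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremintro}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question*}{Question}
\newtheorem{step}{Step}

\newcommand{\defin}[1]{\textbf{#1}}
\newcommand{\FF}{\mathbf F}
\newcommand{\RR}{\mathscr R}
\newcommand{\SR}{\mathscr S}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\acts}{\curvearrowright}
\newcommand{\inv}{^{-1}}
\newcommand{\eps}{\epsilon}
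\newcommand{\abs}[1]{\lvert #1\rvert}

\title{On the generic orbit equivalence class\\ of free group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We look at probability measure preserving actions of the free group $\FF_r$ up to orbit equivalence, from the point of view of Baire category. We prove that for $2\leq r\leq\infty$ one orbit equivalence class is comeager: that of the action of $\FF_r$ on its profinite completion. This answers in the negative a question of Bowen. The proof singles out two approximation properties of equivalence relations, and shows that the ergodic treeable equivalence relations which have both are classified by their cost. It follows that the generic action of the surface group of genus $g$ is orbit equivalent to the generic action of $\FF_{2g-1}$, and that the same holds for the actions of these two groups on their profinite completions.
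\end{abstract}

\noindent\textbf{keywords:}
Orbit equivalence, generic actions, free groups, surface groups, profinite actions, full groups, cost, treeable equivalence relations.

\tableofcontents

\section{Introduction}
\epigraph{\it La mathématique est l'art de donner le même nom à des choses différentes.}{--- H.\ Poincaré, \emph{Science et méthode}}

Let $\Gamma$ be a countable group and let $(X,\mu)$ be a standard atomless probability space. The probability measure preserving (\defin{p.m.p.}) actions of $\Gamma$ on $(X,\mu)$ form a Polish space $A(\Gamma)$ for the \defin{weak topology}, in which $\alpha_n\to\alpha$ when $\mu(\alpha_n(\gamma)D\bigtriangleup\alpha(\gamma)D)\to0$ for every $\gamma\in\Gamma$ and every measurable set $D$. A property holds for the \defin{generic action} when it holds on a comeager subset of $A(\Gamma)$.

The orbits of an action $\alpha$ are the classes of a \defin{p.m.p.\ equivalence relation} $\RR^\alpha$. Two actions are \defin{orbit equivalent} when some isomorphism of probability spaces carries the first equivalence relation to the second. The \defin{full group} $[\RR]$ of a p.m.p.\ equivalence relation $\RR$ consists of the measure-preserving transformations which preserve each $\RR$-class. It is Polish for the complete metric $d_u(T,T')\coloneqq\mu(\{x\colon Tx\neq T'x\})$.

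When $\Gamma$ is infinite and amenable, all its free ergodic actions are orbit equivalent \cite{Dye59,OW80}, and so a single class is comeager in $A(\Gamma)$. The free group $\FF_r$ on $r\geq2$ generators behaves very differently. Its free ergodic actions fall into continuum many classes \cite{GP05}, which cannot be classified by countable structures \cite{IKT09}.

Bowen proved that \emph{the orbit equivalence class of every free action of $\FF_r$ is dense in $A(\FF_r)$}, and asked whether these classes are all meager \cite{Bow15}. A positive answer would have been the first step towards showing that classification remains impossible on every comeager set of actions.

We show that the answer is negative, and we identify the exceptional class. Let $\widehat{\FF}_r$ be the profinite completion of $\FF_r$, equipped with its Haar measure. For $r=\infty$, the completion is taken with respect to the finite quotients in which all but finitely many generators are trivial.

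\begin{theoremintro}
Let $2\leq r\leq\infty$. The generic p.m.p.\ action of $\FF_r$ is orbit equivalent to the translation action $\FF_r\acts\widehat{\FF}_r$.
\end{theoremintro}

So exactly one orbit equivalence class is not meager. To our knowledge, no non-amenable group was known to have a comeager class. The theorem also shows that \emph{the generic action of $\FF_r$ has a well-defined crossed product von Neumann algebra, namely $L^\infty(\widehat{\FF}_r)\rtimes\FF_r$}. Nothing similar holds for conjugacy: all conjugacy classes are meager, and the generic action is weakly mixing, so it has no non-trivial finite factor.

The theorem comes from an intrinsic description of this equivalence relation. We introduce two properties, being \emph{approximately profinite} and having \emph{dense coboundaries} (Definitions~\ref{def:AP} and~\ref{def:DC}), and obtain the following analogue of Dye's theorem: \emph{two ergodic treeable equivalence relations with these two properties are isomorphic if and only if they have the same cost} (Theorem~\ref{thm:classification}).

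This applies to other groups. If $\Gamma_g$ is the fundamental group of the closed orientable surface of genus $g\geq2$, then \emph{the generic action of $\Gamma_g$ and the action $\Gamma_g\acts\widehat{\Gamma}_g$ are both orbit equivalent to $\FF_{2g-1}\acts\widehat{\FF}_{2g-1}$} (Corollary~\ref{cor:groups}). Profinite actions with spectral gap are, on the contrary, rigid under orbit equivalence \cite{Ioa16}.

Here is how these results relate to earlier work. Bowen \cite{Bow03} and Kechris \cite{Kec12} proved that the actions of $\FF_r$ which factor through a finite quotient are dense, and Kechris showed that the conjugacy class of the action on the profinite completion is dense. The density of coboundaries is familiar from the study of existentially closed actions \cite{BHI24,GST25}. The idea of changing the generators of an equivalence relation by moving them along an ergodic subrelation goes back to Gaboriau \cite{Gab00} and Hjorth \cite{Hjo06}. It was developed by Le Maître \cite{LM14} and, under the name of edge sliding, by Miller and Tserunyan \cite{MT17}. Bowen's density theorem changes the generators so as to imitate any given action \emph{approximately}.

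Our proof has features in common with the construction of totipotent actions by Carderi, Gaboriau and Le Maître \cite{CGL23}. Given an ergodic equivalence relation of cost $<r$, they reshape its generators along an ergodic hyperfinite subrelation. They then perturb them on a small set so that the resulting $\FF_r$-action mimics a whole sequence of finite actions, while still having the prescribed orbits. The finite actions are placed in a spare part of the space, which exists because the cost is less than $r$.

In our setting the cost is exactly $r$, and we copy the finite actions on the \emph{whole} space. There is no longer any spare part. Instead, the two approximation properties ensure that the next finite action is already present outside a small set (Proposition~\ref{prop:extension}). It remains to reglue the generators on that set without changing the orbits (Proposition~\ref{prop:repair}). The difficulty is that an ergodic generator is needed to do the regluing, whereas exact finite factors prevent the generators from being ergodic. We therefore use the first generator to repair the others, in such a way that the correct edges generate an ergodic subrelation. This subrelation then repairs the first generator. The notion of a \emph{loose} action (Definition~\ref{def:loose}) allows us to repeat the process indefinitely.

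Finally, recall that a group is \defin{strongly treeable} when all its free p.m.p.\ actions generate treeable equivalence relations. Corollary~\ref{cor:groups} deals with those whose finite actions are dense. We use this last assumption only to obtain approximate profiniteness of the generic action, and we do not know whether it is needed for a comeager class to exist.

\begin{question*}
Does every infinite strongly treeable group have a comeager orbit equivalence class?
\end{question*}

\section{Approximation properties and generic actions}

All maps are measurable and null sets are ignored. We abbreviate $\mu(\{x\colon f(x)\neq f'(x)\})$ to $\mu(f\neq f')$. A map $\rho$ from $X$ to a finite set $C$ is \defin{uniform} if each of its fibers has measure $1/\abs C$. Since $\mu$ has no atoms, a finite-valued map whose law is within $\eta$ of a given law in total variation can be changed on a set of measure at most $\eta$ so as to have exactly that law.

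\begin{definition}\label{def:AP}
A p.m.p.\ equivalence relation $\RR$ is \defin{approximately profinite} if for all $T_1,\dots,T_m\in[\RR]$, every finite-valued map $p$ on $X$ and every $\eps>0$, there are a uniform map $\rho\colon X\to C$, permutations $\tau_1,\dots,\tau_m\in\Sym(C)$ and a map $g$ on $C$ such that
\[
\mu(p\neq g\rho)<\eps\qquad\text{and}\qquad\mu(\rho T_j\neq\tau_j\rho)<\eps\quad\text{for all }j\leq m.
\]
\end{definition}

A \defin{cocycle} with values in a group $K$ is a map $c\colon\RR\to K$ satisfying $c(z,y)c(y,x)=c(z,x)$.

\begin{definition}\label{def:DC}
A p.m.p.\ equivalence relation $\RR$ has \defin{dense coboundaries} if for every finite group $K$, every cocycle $c\colon\RR\to K$, all $T_1,\dots,T_m\in[\RR]$ and every $\eps>0$, there is a map $f\colon X\to K$ such that
\[
\mu(\{x\colon f(T_jx)\neq c(T_jx,x)f(x)\})<\eps\quad\text{for all }j\leq m.
\]
\end{definition}

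Both properties are invariant under isomorphism. We say that an action $\alpha$ has them when $\RR^\alpha$ does.

\begin{lemma}\label{lem:generators}
When $\RR=\RR^\alpha$ for some $\alpha\in A(\Gamma)$, it suffices to check each of the two definitions for $T_1,\dots,T_m\in\alpha(\Gamma)$.
\end{lemma}

\begin{proof}
Let $T_1,\dots,T_m\in[\RR]$ and $\eta>0$. Choose a finite set $\Sigma\subseteq\Gamma$ and maps $\gamma_j\colon X\to\Sigma$ such that $T_jx=\alpha(\gamma_j(x))x$ outside a set of measure $<\eta$. If $f$ satisfies Definition~\ref{def:DC} for $\alpha(\Sigma)$ with error $\eta/\abs\Sigma$, then it does so for the $T_j$ with error $2\eta$.

For Definition~\ref{def:AP}, we apply the hypothesis to $\alpha(\Sigma)$ and to the map $(p,\gamma_1,\dots,\gamma_m)$, with error $\eta/\abs\Sigma$. This gives $\rho\colon X\to C$, permutations $(\tau_\gamma)_{\gamma\in\Sigma}$ and maps $g,g_j$ on $C$ with $\mu(p\neq g\rho)<\eta$ and $\mu(\gamma_j\neq g_j\rho)<\eta$. The map $\tau_j^0\colon c\mapsto\tau_{g_j(c)}(c)$ satisfies $\mu(\rho T_j\neq\tau_j^0\rho)<3\eta$. Since $\rho T_j$ is uniform, the image of $\tau_j^0$ has more than $(1-3\eta)\abs C$ elements. So $\tau_j^0$ agrees with some permutation $\tau_j$ on that many points, and $\mu(\rho T_j\neq\tau_j\rho)<6\eta$.
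\end{proof}

\begin{lemma}\label{lem:restriction}
Let $\RR$ be ergodic and let $Y\subseteq X$ have positive measure. Each of the two properties passes from $\RR$ to its restriction $\RR_{\restriction Y}$, endowed with the normalized measure.
\end{lemma}

\begin{proof}
We extend the elements of $[\RR_{\restriction Y}]$ by the identity outside $Y$. Let $e\colon X\to Y$ be a map which is the identity on $Y$ and whose graph lies in $\RR$. A cocycle $c$ of $\RR_{\restriction Y}$ extends to the cocycle $(y,x)\mapsto c(e(y),e(x))$ of $\RR$, which settles the case of dense coboundaries.

Now let $T_1,\dots,T_m\in[\RR_{\restriction Y}]$ and let $p$ be a finite-valued map on $Y$. Extend $p$ by a new value $*$ outside $Y$, and take $\rho_0\colon X\to C_0$, $\tau_j$ and $g$ as in Definition~\ref{def:AP} with error $\eta$. The set $C\coloneqq\{c\in C_0\colon g(c)\neq*\}$ satisfies $\mu(Y\bigtriangleup\rho_0\inv(C))<\eta$. Changing $\rho_0$ on a subset of $Y$ of measure $O(\eta)$ thus gives a uniform map $\rho\colon Y\to C$. We extend the restriction of $\tau_j$ to $C\cap\tau_j\inv(C)$ to a permutation of $C$. All the errors are then $O(\eta/\mu(Y))$.
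\end{proof}

A group $\Gamma$ has \defin{property MD} if the actions which factor through a finite quotient are dense in $A(\Gamma)$. This property passes to subgroups \cite{Kec12}. It holds for free groups of finite rank \cite{Bow03,Kec12}, and therefore for $\FF_\infty$, since a basic open set constrains only finitely many generators.

\begin{proposition}\label{prop:generic}
Let $\Gamma$ be a countable group.
\begin{enumerate}[label=(\roman*)]
\item The generic action of $\Gamma$ has dense coboundaries.
\item If $\Gamma$ has property MD, then its generic action is approximately profinite.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix an increasing sequence $(\mathcal D_n)$ of finite algebras of measurable sets whose union $\mathcal D$ is dense in the measure algebra.

(i) Consider a finite group $K$, a finite set $\Sigma\subseteq\Gamma$ and a family $\kappa=(\kappa_\gamma)_{\gamma\in\Sigma}$ of $\mathcal D$-measurable maps $X\to K$. Put
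\[
\Delta_\kappa(\alpha)\coloneqq\inf_{f\colon X\to K}\ \sum_{\gamma\in\Sigma}\mu\big(\{x\colon f(\alpha(\gamma)x)\neq\kappa_\gamma(x)f(x)\}\big).
\]
This is an infimum of continuous functions on $A(\Gamma)$, so it is upper semicontinuous and its points of continuity form a comeager set. There are countably many choices of $(K,\Sigma,\kappa)$, so the generic $\alpha$ is a point of continuity of every $\Delta_\kappa$. We show that such an $\alpha$ has dense coboundaries.

Let $c\colon\RR^\alpha\to K$ be a cocycle, write $c_\gamma(x)\coloneqq c(\alpha(\gamma)x,x)$, and fix $\Sigma$ and $\eta>0$. Choose $\kappa$ with $\sum_{\gamma\in\Sigma}\mu(\kappa_\gamma\neq c_\gamma)<\eta$. Let $\tilde\alpha$ be the skew product action on $X\times K$, given by
\[
\tilde\alpha(\gamma)(x,k)\coloneqq(\alpha(\gamma)x,c_\gamma(x)k).
\]
Pick isomorphisms $\Phi_n\colon X\to X\times K$ such that $\Phi_n(D)=D\times K$ for all $D\in\mathcal D_n$, and set $\alpha_n\coloneqq\Phi_n\inv\tilde\alpha\Phi_n$. For $D,D'\in\mathcal D_n$ we have $\mu(\alpha_n(\gamma)D\cap D')=\mu(\alpha(\gamma)D\cap D')$, so that $\alpha_n\to\alpha$.

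As soon as $\kappa$ is $\mathcal D_n$-measurable, taking for $f$ the $K$-coordinate of $\Phi_n$ shows that $\Delta_\kappa(\alpha_n)<\eta$. By continuity $\Delta_\kappa(\alpha)\leq\eta$. Some $f$ then satisfies Definition~\ref{def:DC} for $\alpha(\Sigma)$ with error $2\eta$, and Lemma~\ref{lem:generators} applies.

(ii) Fix a finite set $\Sigma\subseteq\Gamma$, a $\mathcal D$-measurable map $p$ with finitely many integer values, and a rational $\eps>0$. The actions $\alpha$ for which the conclusion of Definition~\ref{def:AP} holds for $\alpha(\Sigma)$, $p$ and $\eps$ form an open set. By Lemma~\ref{lem:generators} and property MD, it is enough to see that this set contains every action which factors through a finite group $G$.

For such an action, $X$ is a finite disjoint union of invariant sets of the form $G/H\times Y$, with $G$ acting on the first coordinate. After subdividing the sets $Y$, we may assume that $p$ is constant on each slice $\{hH\}\times Y$. Given $L\in\mathbb N$, we cut each $Y$ so that every slice splits into cells of measure $1/L$ and a remainder of measure $<1/L$. These cells are permuted by $G$, and $p$ is constant on each of them. The union of the remainders has measure a multiple of $1/L$, which tends to $0$ as $L\to\infty$. We cut it arbitrarily into cells of measure $1/L$ and let the permutations $\tau_\gamma$ fix those cells. For large $L$ the resulting uniform map is as required.
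\end{proof}

The next proposition is needed only for Corollary~\ref{cor:groups}.

\begin{proposition}\label{prop:completion}
Let $\Gamma$ be an infinite finitely generated group with property MD. Then $\Gamma\acts\widehat\Gamma$ is approximately profinite and has dense coboundaries.
\end{proposition}

\begin{proof}
Property MD implies that $\Gamma$ is residually finite, so this action is free and ergodic. The quotient maps $\widehat\Gamma\to\Gamma/N$ and Lemma~\ref{lem:generators} show that it is approximately profinite.

Let $c$ be a cocycle with values in a finite group $K$, let $\Sigma\subseteq\Gamma$ be finite and let $\eta>0$. There are a finite index normal subgroup $N$ and maps $\kappa_\gamma\colon\Gamma/N\to K$ which, viewed as maps on $\widehat\Gamma$, satisfy $\sum_{\gamma\in\Sigma}\mu(\kappa_\gamma\neq c_\gamma)<\eta$. Given a p.m.p.\ $\Gamma$-space $(Z,\nu)$, an equivariant map $\pi\colon Z\to\Gamma/N$ and a map $f\colon Z\to K$, define the \emph{defect} of $f$ as
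\[
\sum_{\gamma\in\Sigma}\nu\big(\{z\colon f(\gamma z)\neq\kappa_\gamma(\pi z)f(z)\}\big).
\]
On the skew product $Z=\widehat\Gamma\times K$, the second coordinate $f$ has defect $<\eta$.

The action on $Z$ is induced from the action of $N$ on $\pi\inv(N)$. Since $N$ has property MD, we can replace this $N$-action by a weakly close one which factors through a finite quotient, and induce again. We obtain a $\Gamma$-action on $Z$ with finite orbits, for which $\pi$ is equivariant and $f$ still has defect $<\eta$. By averaging, $f$ has defect $<\eta$ on some finite orbit $O$ with its uniform measure. There is an equivariant map $\widehat\Gamma\to O$ compatible with the two projections to $\Gamma/N$. The pullback of $f$ by this map satisfies Definition~\ref{def:DC} for $\Sigma$ with error $2\eta$.
\end{proof}

\section{Full groups and regluing}

From now on $\FF=\FF_r$ is the free group with basis $(s_j)$, where $2\leq r\leq\infty$. An action $\alpha$ of $\FF$ is determined by its \defin{generators} $T_j\coloneqq\alpha(s_j)$. We write $\RR_T$ for the equivalence relation generated by a single transformation $T$. A transformation is \defin{supported} in $V$ when it fixes every point outside $V$.

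We use two standard facts, for which we refer to \cite{KM04,Kec10}.
\begin{itemize}
\item If $\SR$ is ergodic, then any two sets of the same measure are matched by a partial isomorphism whose graph lies in $\SR$. It follows that for every $V$ of positive measure, $[\SR_{\restriction V}]$ is weakly dense in the group $\Aut(V)$ of all measure-preserving transformations of $V$.
\item If $T$ is aperiodic, every set which meets almost every $T$-orbit has subsets of arbitrarily small measure with the same property (the marker lemma).
\end{itemize}

\subsection{Around edge sliding}

The following is a form of the edge sliding of \cite{MT17}.

\begin{lemma}\label{lem:slide}
Let $\alpha$ be a free action of $\FF$ with generators $T_j$, let $U_j\subseteq X$, and let $\SR$ be the equivalence relation generated by the restrictions of the $T_j$ to $X\setminus U_j$. For each $j$, let $z_j\in[\SR]$ be supported in $T_jU_j$. Then the action $\alpha'$ with generators $z_jT_j$ is free and has the same orbits as $\alpha$.
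\end{lemma}

\begin{proof}
For $x\notin U_j$ we have $z_jT_jx=T_jx$. We call the corresponding edges of the two Schreier graphs \emph{common}. They generate $\SR$, so each $z_j$ belongs to the full groups of both actions. Hence the two actions have the same orbits.

Let $\mathcal G$ and $\mathcal G'$ be their Schreier graphs on one orbit. For $x\in U_j$, choose a path of common edges from $T_jx$ to $z_jT_jx$. We define maps $\Phi\colon\mathcal G'\to\mathcal G$ and $\Psi\colon\mathcal G\to\mathcal G'$ which fix the vertices and the common edges. The map $\Phi$ sends the new $s_j$-edge at $x\in U_j$ to the old one followed by the chosen path. The map $\Psi$ sends the old edge to the new one followed by the reversed path. Then $\Psi\Phi$ takes each edge to a path which reduces to that edge, so $\Phi$ is injective on fundamental groups. Since $\mathcal G$ is a tree, so is $\mathcal G'$, which means that $\alpha'$ is free.
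\end{proof}

\begin{remark}\label{rem:conjugate}
Freeness and orbits are also preserved when $T_1$ is replaced by $wT_1w\inv$ with $w\in[\RR_{T_1}]$. Indeed, this transformation is aperiodic and has the same orbits as $T_1$. So a non-trivial reduced word in the new generators acts at each point as a non-trivial reduced word in the old ones.
\end{remark}

An ergodic subrelation allows one to give the reglued edges any admissible pattern, as in the construction of pre-cycles in \cite{LM14,CGL23}.

\begin{lemma}\label{lem:pattern}
Let $\SR$ be an ergodic p.m.p.\ equivalence relation, let $T\in\Aut(X)$, let $\rho\colon X\to C$ be uniform and let $\tau\in\Sym(C)$. If $U$ contains $\{x\colon\rho Tx\neq\tau\rho x\}$, then there is $z\in[\SR]$ supported in $TU$ such that $\rho zT=\tau\rho$.
\end{lemma}

\begin{proof}
For each $c\in C$, the transformation $T$ maps $\rho\inv(c)\setminus U$ onto $\rho\inv(\tau c)\setminus TU$. As $\rho$ is uniform, the sets $T(U\cap\rho\inv(c))$ and $TU\cap\rho\inv(\tau c)$ have the same measure. When $c$ varies they form two partitions of $TU$. By ergodicity, some $z\in[\SR]$ supported in $TU$ carries the first partition to the second.
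\end{proof}

\subsection{From ergodic subrelations to ergodic generators}

\begin{lemma}\label{lem:ergodic}
Let $\SR$ be an ergodic p.m.p.\ equivalence relation on $X$, let $Y\subseteq X$ have positive measure and let $T\in\Aut(Y)$. Suppose that $V\subseteq Y$ meets almost every $T$-orbit, and that $zT$ is aperiodic on $Y$ for every $z\in[\SR]$ supported in $V$. Then $zT$ is ergodic on $Y$ for some such $z$.
\end{lemma}

\begin{proof}
Denote by $T_V$ the first return map of $T$ to $V$. If $z$ is supported in $V$, then $V$ meets almost every $zT$-orbit and the first return map of $zT$ is $zT_V$. So we must find $z\in[\SR_{\restriction V}]$ such that $zT_V$ is ergodic.

Normalize the measure on $V$. For $D$ in a countable dense family of subsets of $V$ and $k\geq1$, let $\mathcal O_{D,k}$ be the set of $Q\in\Aut(V)$ such that
\[
\Big\|\frac1L\sum_{i=0}^{L-1}1_D\circ Q^i-\mu(D)\Big\|_2<\frac1k\quad\text{for some }L\geq1.
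\]
These sets are weakly open, and their intersection is the set of ergodic transformations. By the Baire category theorem in $([\SR_{\restriction V}],d_u)$, it suffices to prove that each open set $\{z\colon zT_V\in\mathcal O_{D,k}\}$ is dense.

Let $z_0\in[\SR_{\restriction V}]$ and $Q\coloneqq z_0T_V$. Since $Q$ is aperiodic, there is a set $V'\subseteq V$ of arbitrarily small measure which meets almost every $Q$-orbit. Choose $y\in\Aut(V')$ such that $yQ_{V'}$ is ergodic on $V'$, and extend $y$ by the identity. Then $yQ$ is ergodic, so it lies in $\mathcal O_{D,k}$. As $[\SR_{\restriction V'}]$ is weakly dense in $\Aut(V')$, there is $y'\in[\SR_{\restriction V'}]$ with $y'Q\in\mathcal O_{D,k}$. Finally $d_u(y'z_0,z_0)\leq\mu(V')$.
\end{proof}

\section{Loose actions and finite factors}

The two propositions of this section make up the inductive step of the proof. The first one turns an approximate finite factor into an exact one. It relies on the following notion.

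\begin{definition}\label{def:loose}
A free action of $\FF$ with generators $T_j$ is \defin{loose} if there is a set $U\subseteq X$ such that
\begin{enumerate}
\item $U$ meets almost every $T_1$-orbit; and
\item the equivalence relation $\SR_U$ generated by the restriction of $T_1$ to $X\setminus U$ and by the $T_j$ for $j\geq2$ is ergodic.
\end{enumerate}
\end{definition}

A free action in which $T_2$ is ergodic is loose, with $U=X$. Since $\SR_U$ increases when $U$ shrinks, the marker lemma shows that $U$ can always be taken of arbitrarily small measure.

\begin{proposition}\label{prop:repair}
Let $\alpha$ be a loose action of $\FF$ with generators $T_j$. Let $C$ be a finite transitive $\FF$-set, let $\rho\colon X\to C$ be uniform, and put $\delta_j\coloneqq\mu(\rho T_j\neq s_j\rho)$. For every $\eps>0$ there is a loose action $\alpha'$ with the same orbits as $\alpha$, for which $\rho$ is equivariant, and whose generators satisfy
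\[
d_u(T_j,T_j')<\delta_j+\eps\quad\text{for all }j.
\]
\end{proposition}

\begin{proof}
Set $\theta\coloneqq\eps/20$. We perform four operations. By Lemma~\ref{lem:slide} and Remark~\ref{rem:conjugate}, each of them preserves freeness and the orbits.

\medskip
(a) \emph{We make the first generator ergodic.} Take $U$ as in Definition~\ref{def:loose}, with $\mu(U)<\theta$. For every $z\in[\SR_U]$ supported in $T_1U$, the transformation $zT_1$ is a generator of a free action by Lemma~\ref{lem:slide}, so it is aperiodic. Lemma~\ref{lem:ergodic} then provides such a $z$ for which $T\coloneqq zT_1$ is ergodic. We have $d_u(T,T_1)<\theta$.

\medskip
(b) \emph{We make sure that each $s_1$-edge of $C$ is represented.} Choose a set $W$ with $W\cap TW=\emptyset$ and $0<\mu(W)<\min(\theta,1/(2\abs C))$. Partition it into sets $(W_c)_{c\in C}$ of positive measure. As $T$ is ergodic, there is $w\in[\RR_T]$, supported in a set of measure at most $4\mu(W)$, such that
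\[
w(W_c)\subseteq\rho\inv(c)\quad\text{and}\quad w(TW_c)\subseteq\rho\inv(s_1c)\qquad\text{for all }c\in C.
\]
Put $T_1^*\coloneqq wTw\inv$. This transformation is ergodic and $d_u(T_1^*,T_1)<9\theta$. Moreover each set
\[
G_c\coloneqq\{x\in\rho\inv(c)\colon\rho T_1^*x=s_1c\}
\]
has positive measure, because it contains $w(W_c)$.

\medskip
(c) \emph{We repair the other generators.} By Lemma~\ref{lem:slide}, applied with $U_1=\emptyset$ and $U_j=X$ for $j\geq2$, we may multiply the generators $T_j$, $j\geq2$, on the left by arbitrary elements of the full group of the ergodic relation $\RR_{T_1^*}$. Lemma~\ref{lem:pattern} thus gives new generators $T_j'$ with
\[
\rho T_j'=s_j\rho\quad\text{and}\quad d_u(T_j,T_j')\leq\delta_j\qquad\text{for all }j\geq2.
\]

We modify $T_2'$ once more. For each $s_2$-cycle $O\subseteq C$, pick $c\in O$. The set $\rho\inv(O)$ is $T_2'$-invariant, and each of its $T_2'$-orbits meets $\rho\inv(c)$. So we can find $V_O\subseteq\rho\inv(c)$, of measure $<\theta/\abs C$, which meets almost all of these orbits. The aperiodicity hypothesis of Lemma~\ref{lem:ergodic} again follows from Lemma~\ref{lem:slide}. We can therefore multiply $T_2'$ by an element of $[\RR_{T_1^*}]$ supported in $V_O$ so that it becomes ergodic on $\rho\inv(O)$. This element preserves $\rho$. After doing so for every $O$, we still have $\rho T_2'=s_2\rho$, and $d_u(T_2,T_2')<\delta_2+\theta$.

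\medskip
(d) \emph{We repair the first generator.} Let $U'$ be the union of $\{x\colon\rho T_1^*x\neq s_1\rho x\}$ and of a set whose measure is positive, less than $\theta$ and less than every $\mu(G_c)$. Then
\[
0<\mu(U')<\delta_1+10\theta\qquad\text{and}\qquad\mu(G_c\setminus U')>0\quad\text{for all }c\in C.
\]
Let $\SR$ be generated by the restriction of $T_1^*$ to $X\setminus U'$ and by the $T_j'$ for $j\geq2$.

We claim that $\SR$ is ergodic. An $\SR$-invariant set is $T_2'$-invariant, so by (c) it has the form $\rho\inv(D)$ for some $D\subseteq C$. The set $D$ is invariant under $s_j$ for $j\geq2$, since $\rho T_j'=s_j\rho$. If $c\in D$, then $T_1^*$ maps the non-null set $G_c\setminus U'$ into both $\rho\inv(D)$ and $\rho\inv(s_1c)$, whence $s_1c\in D$. As $C$ is transitive, $D$ is empty or equal to $C$, and the claim follows.

Lemma~\ref{lem:pattern} now yields $z'\in[\SR]$, supported in $T_1^*U'$, such that $T_1'\coloneqq z'T_1^*$ satisfies $\rho T_1'=s_1\rho$. We have $d_u(T_1,T_1')<\delta_1+19\theta$.

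\medskip
It remains to check that the action $\alpha'$ with generators $T_j'$ is loose, and we use the set $U'$. Since $T_1'$ and $T_1^*$ agree outside $U'$, the relation $\SR_{U'}$ of $\alpha'$ is $\SR$, which is ergodic. For the same reason, the union of the $T_1'$-orbits which avoid $U'$ is $T_1^*$-invariant. It is not conull, so it is null by the ergodicity of $T_1^*$.
\end{proof}

The second proposition supplies the approximate factors. A finite $\FF$-set is \defin{admissible} if all but finitely many $s_j$ act trivially on it, a condition which is void when $r<\infty$. A finite index normal subgroup $N$ is admissible if $\FF/N$ is. The admissible subgroups form a countable family which is closed under finite intersections and has trivial intersection. The group $\widehat\FF$ is the inverse limit of the corresponding quotients.

\begin{proposition}\label{prop:extension}
Let $\alpha$ be a free action of $\FF$, with generators $T_j$, which is approximately profinite and has dense coboundaries. Let $\pi\colon X\to A$ be an equivariant map onto an admissible transitive $\FF$-set. Fix an admissible subgroup $N$, a finite-valued map $p$ on $X$, an integer $m\leq r$ and $\eps>0$. Then there are an admissible transitive $\FF$-set $C$ and a uniform map $\rho\colon X\to C$ such that:
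\begin{enumerate}[label=(\roman*)]
\item $\pi$ is the composition of $\rho$ with an equivariant map $C\to A$;
\item the stabilizers of the points of $C$ are contained in $N$;
\item $\mu(p\neq g\rho)<\eps$ for some map $g$ on $C$;
\item $\mu(\rho T_j\neq s_j\rho)<\eps$ for all $j\leq m$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $A=\FF/H$. Shrinking $N$, we may assume that $N\leq H$ and that the finite group $B\coloneqq\FF/N$ satisfies $1/\abs B<\eps/2$. Increasing $m$, we may assume that $s_j\in N$ for all $j>m$. Fix $\eta>0$ with $(2\abs B+4)\eta<\min(\eps/2,1)$.

\medskip
(a) \emph{We lift $\pi$ approximately to $B$.} Let $t\colon A\to B$ be a section of the projection $B\to A$, and let $K\coloneqq H/N$. As $\alpha$ is free and $\pi$ is equivariant, the formula
\[
c(\alpha(\gamma)x,x)\coloneqq t(\gamma\pi x)\inv\,(\gamma N)\,t(\pi x)
\]
defines a cocycle $\RR^\alpha\to K$. Let $f_0\colon X\to K$ be given by Definition~\ref{def:DC} for $T_1,\dots,T_m$, with some error $\eta'$. The map $f(x)\coloneqq t(\pi x)f_0(x)$ takes values in $B$, lifts $\pi$, and satisfies $\mu(fT_j\neq s_jf)<\eta'$ for $j\leq m$.

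The law of $f$ is thus $\eta'$-almost invariant under generators of $B$, so it tends to the uniform law as $\eta'\to0$. The map $\pi$ is uniform, being equivariant. Hence we can make $f$ uniform by a small change inside each fiber of $\pi$. For $\eta'$ small enough, we obtain a uniform lift $f\colon X\to B$ of $\pi$ with
\[
\mu(fT_j\neq s_jf)<\eta\quad\text{for all }j\leq m.
\]

\medskip
(b) \emph{We refine $f$.} Definition~\ref{def:AP}, applied to the map $(f,p)$, gives a uniform map $\rho_0\colon X\to C_0$, permutations $\tau_j$, and maps $q\colon C_0\to B$ and $g$ such that
\[
\mu(\rho_0T_j\neq\tau_j\rho_0)<\eta\ \ (j\leq m),\qquad\mu(f\neq q\rho_0)<\eta,\qquad\mu(p\neq g\rho_0)<\eta.
\]
Let $k$ be the least cardinality of a fiber of $q$, so that $k/\abs{C_0}\geq1/\abs B-\eta>0$. Choose $C\subseteq C_0$ with exactly $k$ points in each fiber of $q$, and put
\[
E\coloneqq\{x\colon\rho_0x\in C\text{ and }q\rho_0x=fx\}.
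\]
Then $\mu(X\setminus E)\leq(\abs B+1)\eta$.

For $b\in B$, the fiber $f\inv(b)$ has measure $k/\abs C$. It contains the $k$ disjoint sets $E\cap\rho_0\inv(c)$ with $c\in C\cap q\inv(b)$, each of measure at most $1/\abs C$. We enlarge them to a partition of $f\inv(b)$ into sets of measure $1/\abs C$. This defines a uniform map $\rho\colon X\to C$ which agrees with $\rho_0$ on $E$ and satisfies $q\rho=f$. In particular (iii) holds.

For $j\leq m$, consider the restriction of $\tau_j$ to
\[
\{c\in C\colon\tau_jc\in C\text{ and }q\tau_jc=s_jqc\}.
\]
The fibers of $q$ in $C$ all have the same size, so this partial injection extends to a permutation $\sigma_j$ of $C$ with $q\sigma_j=s_jq$. For $j>m$, let $\sigma_j$ be the identity.

Suppose that $x$ and $T_jx$ lie in $E$, that $\rho_0T_jx=\tau_j\rho_0x$ and that $fT_jx=s_jfx$. Then $\rho x$ belongs to the set displayed above, and $\rho T_jx=\sigma_j\rho x$. Consequently
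\[
\mu(\rho T_j\neq\sigma_j\rho)\leq(2\abs B+4)\eta<\eps/2\quad\text{for all }j\leq m.
\]

\medskip
(c) \emph{We make $C$ transitive.} Each orbit of the group generated by the $\sigma_j$ maps onto $B$. Choose representatives $c_1,\dots,c_l$ of these orbits in $q\inv(1)$, and replace $\sigma_1$ by $\sigma_1\circ(c_1\,c_2\cdots c_l)$. We still have $q\sigma_1=s_1q$, and we have changed $\sigma_1$ on at most $k=\abs C/\abs B$ points.

Each former orbit stays connected when the edge from $c_i$ to its former image is deleted, because that edge lies on a cycle. The new edges join the former orbits cyclically. So letting $s_j$ act by $\sigma_j$ turns $C$ into an admissible transitive $\FF$-set. It satisfies (iv) because $1/\abs B<\eps/2$. Properties (i) and (ii) hold because $q\colon C\to B$ is equivariant and $q\rho=f$ lifts $\pi$.
\end{proof}

\section{Proof of the main theorem}

We prove the following statement, and deduce the main theorem from it in the last step.

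\begin{theorem}\label{thm:loose}
Let $\alpha$ be a loose action of $\FF$ which is approximately profinite and has dense coboundaries. Then there is an action $\beta$ of $\FF$ which has the same orbits as $\alpha$ and is conjugate to $\FF\acts\widehat\FF$.
\end{theorem}

\begin{step}[setting up the induction]
Put $\RR\coloneqq\RR^\alpha$. We enumerate the admissible subgroups as $(N_n)_{n\geq0}$ and the elements of $\alpha(\FF)$ as $(h_n)_{n\geq0}$. We also fix a dense sequence $(D_n)_{n\geq0}$ in the measure algebra, and set $p_n\coloneqq(1_{D_0},\dots,1_{D_n})$.

We are going to construct loose actions $\alpha_n$ with $\RR^{\alpha_n}=\RR$, together with $\alpha_n$-equivariant maps $\rho_n\colon X\to C_n$ onto admissible transitive $\FF$-sets. We start with $\alpha_0\coloneqq\alpha$ and with $C_0$ reduced to a point. Our two approximation properties depend only on $\RR$, so every $\alpha_n$ will have them.
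\end{step}

\begin{step}[adding a finite factor]
Suppose that $\alpha_n$ and $\rho_n$ have been constructed. Since $\alpha_n$ generates $\RR$, there is a finite set $\Omega_n\subseteq\FF$ such that
\[
\mu(\{x\colon h_ix\in\alpha_n(\Omega_n)x\})>1-2^{-n}\quad\text{for all }i\leq n.
\]
If $r<\infty$ put $m_n\coloneqq r$. Otherwise choose $m_n\geq\max(n,m_0,\dots,m_{n-1})$ so large that the words in $\Omega_n$ involve only $s_1,\dots,s_{m_n}$.

The metric $d_u$ is bi-invariant, so there is $\eps_n>0$ with the following property: every action $\beta$ such that $d_u(\beta(s_j),\alpha_n(s_j))\leq4\eps_n$ for all $j\leq m_n$ satisfies
\begin{equation}\label{eq:generation}
\mu(\{x\colon h_ix\in\beta(\Omega_n)x\})>1-2^{-n+1}\quad\text{for all }i\leq n.
\end{equation}
For $n\geq1$ we also require that $\eps_n\leq\eps_{n-1}/2$.

We apply Proposition~\ref{prop:extension} to $\alpha_n$, $\rho_n$, $N_n$, $p_n$, $m_n$ and $\eps_n$, and obtain a uniform map $\rho_{n+1}\colon X\to C_{n+1}$. Proposition~\ref{prop:repair} then gives a loose action $\alpha_{n+1}$, generating $\RR$, for which $\rho_{n+1}$ is equivariant and
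\begin{equation}\label{eq:cauchy}
d_u(\alpha_{n+1}(s_j),\alpha_n(s_j))<2\eps_n\quad\text{for all }j\leq m_n.
\end{equation}
\end{step}

\begin{step}[the orbits of the limit]
By \eqref{eq:cauchy}, each sequence $(\alpha_n(s_j))_n$ converges in $[\RR]$. The limits are the generators of an action $\beta$ with $\RR^\beta\subseteq\RR$. For $j\leq m_n$ we have
\[
d_u(\beta(s_j),\alpha_n(s_j))\leq2\sum_{l\geq n}\eps_l\leq4\eps_n.
\]
So \eqref{eq:generation} holds for every $n$. It follows that $h_ix\in\beta(\FF)x$ for every $i$ and almost every $x$, that is, $\RR^\beta=\RR$.
\end{step}

\begin{step}[profiniteness]
By Proposition~\ref{prop:extension}(i), each $\rho_n$ is the composition of $\rho_{n+1}$ with an equivariant map $C_{n+1}\to C_n$. Thus $\rho_n$ is $\alpha_l$-equivariant for all $l\geq n$, and hence $\beta$-equivariant. We get a $\beta$-equivariant map
\[
\rho_\infty\colon X\longrightarrow\varprojlim C_n,
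\]
which sends $\mu$ to the inverse limit of the uniform measures. By Proposition~\ref{prop:extension}(iii), every $D_i$ is a limit of sets which are measurable with respect to $\rho_\infty$. So $\rho_\infty$ is an isomorphism of probability spaces.

Choose compatible base points in the sets $C_n$, and let $H_n$ be their stabilizers. The sequence $(H_n)$ is decreasing. Each $H_n$ contains an admissible subgroup, and $H_{n+1}\leq N_n$ by Proposition~\ref{prop:extension}(ii). Therefore $\varprojlim C_n=\varprojlim\FF/H_n$ is isomorphic to $\widehat\FF$ as a p.m.p.\ $\FF$-space. This proves Theorem~\ref{thm:loose}.
\end{step}

\begin{step}[genericity]
The generic action of $\FF$ is free, and its second generator is ergodic, since $A(\FF)=\Aut(X)^r$ and the generic transformation is ergodic (see \cite{Kec10} for both facts). So the generic action is loose. By Proposition~\ref{prop:generic}, it is also approximately profinite and has dense coboundaries. Theorem~\ref{thm:loose} now shows that it is orbit equivalent to $\FF\acts\widehat\FF$, which completes the proof of the main theorem.\qed
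\end{step}

\begin{remark}
The number $\eps_0$ can be taken as small as we wish. Hence for finite $r$, \emph{the generic action of $\FF_r$ can be turned into the action on the profinite completion by changing its generators on a set of arbitrarily small measure, without changing its orbits.}
\end{remark}

\section{Treeable equivalence relations and surface groups}

A \defin{graphing} of $\RR$ is a countable family of partial isomorphisms which generates $\RR$. Its cost is the sum of the measures of their domains, and the \defin{cost} of $\RR$ is the infimum of the costs of its graphings. A \defin{treeing} is a graphing which induces a tree on almost every class, and $\RR$ is \defin{treeable} if it has one. We need the following results about an ergodic treeable equivalence relation $\RR$ on $(X,\mu)$ of cost $c$.
\begin{itemize}
\item Every treeing of $\RR$ has cost $c$. If $c=1$, then $\RR$ is hyperfinite \cite{Gab00}.
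\item If $\mu(Y)>0$, then $\RR_{\restriction Y}$ is treeable, and its cost for the normalized measure is $1+(c-1)/\mu(Y)$ \cite{Gab00}.
\item If $c\in\{2,3,\dots,\infty\}$, then $\RR$ is generated by a free action of $\FF_c$ \cite{Hjo06}, which can be chosen so that each generator is ergodic \cite{MT17}.
\end{itemize}

\begin{theorem}\label{thm:classification}
Let $\RR_1$ and $\RR_2$ be ergodic treeable p.m.p.\ equivalence relations on $(X,\mu)$ which are approximately profinite and have dense coboundaries. They are isomorphic if and only if they have the same cost.
\end{theorem}

\begin{proof}
Cost is an isomorphism invariant. Conversely, suppose that both relations have cost $c$. If $c=1$, they are hyperfinite and Dye's theorem \cite{Dye59} applies.

If $c>1$, choose a set $Y$ such that $r\coloneqq1+(c-1)/\mu(Y)$ belongs to $\{2,3,\dots,\infty\}$. The restrictions of $\RR_1$ and $\RR_2$ to $Y$ are ergodic and treeable of cost $r$, so each of them is generated by a loose action of $\FF_r$. By Lemma~\ref{lem:restriction} and Theorem~\ref{thm:loose}, both are isomorphic to the orbit equivalence relation of $\FF_r\acts\widehat\FF_r$.

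Let $\Phi\colon Y\to Y$ be an isomorphism between these restrictions. Partition $X\setminus Y$ into finitely many sets $X_l$ with $\mu(X_l)\leq\mu(Y)$. By ergodicity there are partial isomorphisms $\varphi_l\colon X_l\to Y_l\subseteq Y$ in $\RR_1$ and $\psi_l\colon\Phi(Y_l)\to X_l$ in $\RR_2$. Extending $\Phi$ by $\psi_l\Phi\varphi_l$ on each $X_l$ gives an isomorphism from $\RR_1$ to $\RR_2$.
\end{proof}

\begin{corollary}\label{cor:groups}
Let $\Gamma$ be an infinite finitely generated strongly treeable group with property MD. Then the generic action of $\Gamma$ is orbit equivalent to $\Gamma\acts\widehat\Gamma$, and the orbit equivalence relation of the latter depends only on its cost.

In particular, for $g\geq2$, the generic action of $\Gamma_g$ and the action $\Gamma_g\acts\widehat\Gamma_g$ are orbit equivalent to $\FF_{2g-1}\acts\widehat\FF_{2g-1}$.
\end{corollary}

\begin{proof}
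An infinite group with a treeable free p.m.p.\ action does not have property (T) \cite{AS90}. So the generic action of $\Gamma$ is free and ergodic \cite{Kec10}, as is the action on $\widehat\Gamma$. Any two free actions of $\Gamma$ have the same cost, because a treeing of either one lifts to a treeing of their product with the same cost. The first assertions now follow from Propositions~\ref{prop:generic} and~\ref{prop:completion} and from Theorem~\ref{thm:classification}.

The group $\Gamma_g$ is strongly treeable \cite{CGMT21} and has property MD \cite{BT13}. Its free actions have cost $2g-1$, as do those of $\FF_{2g-1}$ \cite{Gab00}.
\end{proof}

\begin{remark}
Let $\RR$ be the orbit equivalence relation of $\FF_\infty\acts\widehat\FF_\infty$. By the main theorem and Proposition~\ref{prop:generic}, it has both approximation properties. All its restrictions to sets of positive measure have infinite cost, so Lemma~\ref{lem:restriction} and Theorem~\ref{thm:classification} show that they are isomorphic to $\RR$. Popa and Vaes constructed free ergodic actions of $\FF_\infty$ with a wide range of prescribed fundamental groups \cite{PV10}. We see that only one of these groups is typical: \emph{the equivalence relation of the generic action of $\FF_\infty$ has fundamental group $\mathbb R_{>0}$.}
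\end{remark}

\begin{thebibliography}{CGMT21}

\bibitem[AS90]{AS90}
S.~Adams and R.~Spatzier.
Kazhdan groups, cocycles and trees.
\emph{Amer. J. Math.}, 112, 1990.

\bibitem[BHI24]{BHI24}
A.~Berenstein, C.~W. Henson, and T.~Ibarlucía.
Existentially closed measure-preserving actions of free groups.
\emph{Fund. Math.}, 264, 2024.

\bibitem[Bow03]{Bow03}
L.~Bowen.
Periodicity and circle packings of the hyperbolic plane.
\emph{Geom. Dedicata}, 102, 2003.

\bibitem[Bow15]{Bow15}
L.~Bowen.
Weak density of orbit equivalence classes of free group actions.
\emph{Groups Geom. Dyn.}, 9, 2015.

\bibitem[BT13]{BT13}
L.~Bowen and R.~Tucker-Drob.
On a co-induction question of Kechris.
\emph{Israel J. Math.}, 194, 2013.

\bibitem[CGL23]{CGL23}
A.~Carderi, D.~Gaboriau, and F.~Le Maître.
On dense totipotent free subgroups in full groups.
\emph{Geom. Topol.}, 27, 2023. arXiv:2009.03080.

\bibitem[CGMT21]{CGMT21}
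C.~Conley, D.~Gaboriau, A.~Marks, and R.~Tucker-Drob.
One-ended spanning subforests and treeability of groups.
arXiv:2104.07431, 2021.

\bibitem[Dye59]{Dye59}
H.~A. Dye.
On groups of measure preserving transformations.~I.
\emph{Amer. J. Math.}, 81, 1959.

\bibitem[Gab00]{Gab00}
D.~Gaboriau.
Coût des relations d'équivalence et des groupes.
\emph{Invent. Math.}, 139, 2000.

\bibitem[GP05]{GP05}
D.~Gaboriau and S.~Popa.
An uncountable family of nonorbit equivalent actions of $\mathbb F_n$.
\emph{J. Amer. Math. Soc.}, 18, 2005.

\bibitem[GST25]{GST25}
I.~Goldbring, B.~Seward, and R.~Tucker-Drob.
Existentially closed measure-preserving actions of approximately treeable groups.
Preprint, 2025.

\bibitem[Hjo06]{Hjo06}
G.~Hjorth.
A lemma for cost attained.
\emph{Ann. Pure Appl. Logic}, 143, 2006.

\bibitem[Ioa16]{Ioa16}
A.~Ioana.
Orbit equivalence and Borel reducibility rigidity for profinite actions with spectral gap.
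\emph{J. Eur. Math. Soc.}, 18, 2016.

\bibitem[IKT09]{IKT09}
A.~Ioana, A.~S. Kechris, and T.~Tsankov.
Subequivalence relations and positive-definite functions.
\emph{Groups Geom. Dyn.}, 3, 2009.

\bibitem[Kec10]{Kec10}
A.~S. Kechris.
\emph{Global aspects of ergodic group actions}.
Math. Surveys Monogr. 160, Amer. Math. Soc., 2010.

\bibitem[Kec12]{Kec12}
A.~S. Kechris.
Weak containment in the space of actions of a free group.
\emph{Israel J. Math.}, 189, 2012.

\bibitem[KM04]{KM04}
A.~S. Kechris and B.~D. Miller.
\emph{Topics in orbit equivalence}.
Lecture Notes in Math. 1852, Springer, 2004.

\bibitem[LM14]{LM14}
F.~Le Maître.
The number of topological generators for full groups of ergodic equivalence relations.
\emph{Invent. Math.}, 198, 2014.

\bibitem[MT17]{MT17}
B.~D. Miller and A.~Tserunyan.
Edge sliding and ergodic hyperfinite decomposition.
arXiv:1710.06019, 2017.

\bibitem[OW80]{OW80}
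D.~Ornstein and B.~Weiss.
Ergodic theory of amenable group actions.~I. The Rohlin lemma.
\emph{Bull. Amer. Math. Soc.}, 2, 1980.

\bibitem[PV10]{PV10}
S.~Popa and S.~Vaes.
Actions of $\mathbb F_\infty$ whose II$_1$ factors and orbit equivalence relations have prescribed fundamental group.
\emph{J. Amer. Math. Soc.}, 23, 2010.

\end{thebibliography}
\end{document}
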